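# The abstract simplicity problem for compactly generated totally disconnected groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathscr S$ be the class of non-discrete, compactly generated, topologically simple, totally disconnected locally compact groups. Caprace, Reid and Willis asked whether every group in $\mathscr S$ is abstractly simple. We show that the answer is no, and determine exactly how abstract simplicity can fail. Every $G\in\mathscr S$ has a smallest non-trivial normal subgroup $H$, which is abstractly simple, and $H=G$ if and only if $G$ is perfect. The groups $G/H$ that occur are exactly the quotients of second countable prosoluble groups, involving finitely many primes, by countable dense normal subgroups. In particular, a finite group is an abstract quotient of a group in $\mathscr S$ if and only if it is soluble.

## 1. Introduction

We write t.d.l.c. for "totally disconnected locally compact". Normal subgroups are not assumed to be closed. A non-trivial topological group is *topologically simple* if all its non-trivial normal subgroups are dense. It is *abstractly simple* if it is simple as a group.

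Abstract simplicity has been proved for one family in $\mathscr S$ after another: algebraic groups and groups acting on trees (Tits [T1, T2]), automorphism groups of right-angled buildings (Caprace [C]), Kac–Moody groups (Marquis [M]), Smith's universal groups [S], and alternating full groups (Garrido–Reid [GR]). The class is large: it has $2^{\aleph_0}$ local isomorphism types [C+]. Without compact generation, topological simplicity does not imply abstract simplicity [W]. With it, the following has remained open. It is Question 1 of Caprace–Reid–Willis [CRW2] and Problem 5.3 of Caprace–Monod [CM].

> *Can a group in $\mathscr S$ have a proper dense normal subgroup?*

The best general results are due to Caprace, Reid and Willis. Call a subgroup *locally normal* if its normaliser is open, and let $G\in\mathscr S$.

* If some element of $G$ has a non-trivial contraction group, then $G$ has a smallest non-trivial normal subgroup, and that subgroup is simple [CRW1].
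* $G$ is abstractly simple if and only if it has both of the following properties [CRW2, §1.3].
  * **(S1)** Every non-trivial normal subgroup contains an infinite commensurated compact locally normal subgroup of $G$.
  * **(S2)** Every infinite commensurated compact subgroup is open.
* (S1) holds if $G$ has a non-trivial centraliser lattice, or a topologically finitely generated compact open subgroup [CRW2, §1.8].
* $G$ is abstractly simple if it is locally decomposable, or if it has a topologically finitely generated compact open subgroup $U$ with $U/\overline{[U,U]}$ finite [CRW2, §1.8].

We settle the problem for the whole class.

**Theorem A.** *Let $G\in\mathscr S$.*

1. *$G$ has a smallest non-trivial normal subgroup $H(G)$. It is abstractly simple, it is the normal closure of an infinite commensurated compact locally normal subgroup, and it belongs to $\mathscr S$ for a finer group topology.*
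2. *$G$ is abstractly simple if and only if $G=[G,G]$.*
3. *If $G$ has a compact open subgroup $U$ that is just infinite, or for which $U/\overline{[U,U]}$ is finite, then $G$ is abstractly simple.*

Call $(P,D)$ an *admissible pair* if $P$ is a second countable prosoluble profinite group whose order involves only finitely many primes, and $D$ is a countable dense normal subgroup of $P$.

**Theorem B.** *A group is isomorphic to $G/H(G)$ for some $G\in\mathscr S$ if and only if it is isomorphic to $P/D$ for some admissible pair $(P,D)$.*

For example, some $G\in\mathscr S$ has $G/[G,G]\cong\mathbb Z_p/\mathbb Z$.

**Corollary C.**

1. *A finite group is an abstract quotient of a group in $\mathscr S$ if and only if it is soluble. In particular, some group in $\mathscr S$ has a subgroup of index two.*
2. *Every group in $\mathscr S$ has (S1). Property (S2) is equivalent to abstract simplicity, and it can fail.*
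3. *There is $H\in\mathscr S$ such that $\operatorname{Inn}(H)$ is not closed in $\operatorname{Aut}(H)$, with its usual (Braconnier) topology.*

Part 3 answers Problem 5.4 of [CM].

The positive results rest on a Fourier-analytic argument, valid in every compactly generated t.d.l.c. group (§2). It shows that the distribution of a product of finitely many random commutators is invariant under a large compact subgroup. Theorem A and the "only if" half of Theorem B follow in §3. The examples are built in §§4–5, and Corollary C is proved in §6.

**Conventions.** We write $[x,y]=xyx^{-1}y^{-1}$ and $X^g=g^{-1}Xg$. We use two standard facts.

**(F1)** Let $K$ be a compact subgroup of a Hausdorff topological group, and let $G$ be a subgroup that contains and commensurates $K$. Then $G$ has a group topology in which $K$, with its given topology, is open. Indeed, each $K\cap K^g$ is closed of finite index, hence open, in both $K$ and $K^g$.

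**(F2)** Each element of a countable normal subgroup of a compact group has an open centraliser. Indeed, the centraliser is closed of countable index, so Baire's theorem applies.

## 2. A compact subgroup contained in every dense normal subgroup

**Theorem 2.1.** *Let $G$ be a compactly generated t.d.l.c. group and $U$ a compact open subgroup. There is a closed normal subgroup $K$ of $U$, commensurated by $G$, with the following properties.*

1. *Every dense normal subgroup of $G$ contains $K$.*
2. *Let $H$ be the normal closure of $K$ in $G$. For every identity neighbourhood $O$, the set $HO$ contains an open normal subgroup of $G$.*

*Proof.* Choose a compact generating set $C$ with $U\subseteq C=C^{-1}=UCU$. Put
$$V=\bigcap_{c\in C}U^c,\qquad V_c=V\cap V^c\quad(c\in C).$$
Since $C$ is a finite union of cosets of $U$, the group $V$ is open. It is normal in $U$. For $c\in C$ we have $V\le U^c$ and $V^c\le U$. Hence $V$ and $V^c$ normalise each other, and $V_c$ is normal in $VV^c$.

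Let $\chi$ be the character of a continuous irreducible complex representation of $V$. Define a character of $V^c$ by $\chi^c(x)=\chi(cxc^{-1})$. As in Mackey theory, say that $c$ *intertwines* $\chi$ if the restrictions of $\chi$ and $\chi^c$ to $V_c$ have a common irreducible constituent. This depends only on the coset $Vc$.

Let $\mathcal E$ be the set of irreducible characters of $V$ that are intertwined by every $c\in C$, and put
$$K=\bigcap_{\chi\in\mathcal E}\ker\chi .$$

**Step 1. If $\chi\in\mathcal E$ and $c\in C$, then $\chi=\chi^c$ on $V_c$.**

For $u\in U$ we have $V_u=V$, so $\chi^u=\chi$ by irreducibility. Thus $\chi$ is invariant under $U$, and in particular under $V^c$. Likewise $\chi^c$ is invariant under $U^c$, and in particular under $V$.

By Clifford's theorem, $\chi|_{V_c}$ is a multiple of the sum of one $V$-orbit of irreducible characters of $V_c$. This orbit is $V^c$-invariant, so it is a $VV^c$-orbit. In the same way, $\chi^c|_{V_c}$ is a multiple of the sum of one $VV^c$-orbit. The two orbits meet, so they coincide. The two restrictions are therefore proportional, and they agree at the identity.

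Consequently, if $J$ is an intersection of kernels of members of $\mathcal E$, then
$$J\trianglelefteq U\qquad\text{and}\qquad c\,(J\cap V^c)\,c^{-1}\le J\quad\text{for all }c\in C. \tag{1}$$
Taking $J=K$, we see that $K\cap K^c$ is open in $K$ for all $c\in C$. As $C$ is symmetric and generates $G$, the group $K$ is commensurated.

**Step 2. Proof of (2).**

We may assume that $O$ is an open subgroup contained in every $V_c$. By compactness, some finite intersection $J$ of kernels of members of $\mathcal E$ lies in $KO$. Then $J$ is open and $J=K(J\cap O)$. By equation (1),
$$cJc^{-1}\subseteq (cKc^{-1})J\subseteq HJ\qquad (c\in C).$$
So $HJ$ is an open normal subgroup of $G$ contained in $HO$.

**Step 3. Every dense normal subgroup $N$ contains $K$.**

Choose $s_1,\dots,s_n\in N$ with $C=\bigcup_i Vs_i$. Let $\nu_i$ be the image of the Haar probability measure of $V_{s_i}$ under the continuous map
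$$V_{s_i}\to V,\qquad x\mapsto x^{-1}s_ixs_i^{-1}.$$
The support of $\nu_i$ is the image of this map. It is compact, contains $1$, and lies in $N$. The support of $\nu=\nu_1*\dots*\nu_n$ is the product of these supports, so
$$1\in\operatorname{supp}\nu\subseteq N .$$

Let $\sigma$ be an irreducible representation of $V$, with character $\chi$. Consider
$$\sigma(\nu_i)=\int_{V_{s_i}}\sigma(x)^{-1}\,\sigma(s_ixs_i^{-1})\,dx .$$
The substitution $x\mapsto xy$ shows that
$$\sigma(y)\,\sigma(\nu_i)=\sigma(\nu_i)\,\sigma(s_iys_i^{-1})\qquad(y\in V_{s_i}).$$
Hence $\sigma(\nu_i)=0$ unless $s_i$ intertwines $\chi$. It follows that $\sigma(\nu)=\sigma(\nu_1)\cdots\sigma(\nu_n)$ vanishes unless $\chi\in\mathcal E$.

Let $k\in K$. For every $\sigma$, either $\sigma(\nu)=0$ or $\sigma(k)=1$. In both cases $\sigma(\delta_k*\nu)=\sigma(\nu)$. By the Peter–Weyl theorem, $\delta_k*\nu=\nu$. Thus $\operatorname{supp}\nu$ is invariant under left multiplication by $K$. Since it contains $1$, we get $K\subseteq\operatorname{supp}\nu\subseteq N$. ∎

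## 3. Normal subgroups of groups in $\mathscr S$

Let $G\in\mathscr S$. It has no proper open normal subgroup, so by van Dantzig's theorem it is neither compact nor abelian. Hence its centre and its compact normal subgroups are trivial.

Let $U$ be any compact open subgroup, and take $C,K,H$ as in §2. By Theorem 2.1(2), $K\ne1$. By Theorem 2.1(1), **$H$ is the smallest non-trivial normal subgroup of $G$**. In particular, $H=H(G)$ is dense and independent of the choices made. Fix $t_1=1,t_2,\dots,t_m\in H$ with $C=\bigcup_i t_iU$.

Let $G'$ denote the group $G$ with the topology (F1) in which $K$ is open. We give $H$ its topology as an open subgroup of $G'$.

**Lemma 3.1.** *The conjugation action $G\times H\to H$ is continuous.*

*Proof.* For $h\in G$ define $\kappa_h:G\to G'$ by $\kappa_h(g)=ghg^{-1}$. The elements $h$ for which $\kappa_h$ is continuous form a subgroup. This subgroup is normal, since $\kappa_{xhx^{-1}}(g)=\kappa_h(gx)$.

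For fixed $g_0\in G$, the map
$$U\times K\to G',\qquad (u,k)\mapsto\kappa_k(g_0u)=g_0(uku^{-1})g_0^{-1}$$
is continuous. So our subgroup contains $K$, and hence $H$. Joint continuity now follows from $\kappa_{hk}(g_0u)=\kappa_h(g_0u)\kappa_k(g_0u)$. ∎

**Proof of Theorem A(1).** The subgroup generated by $K$ and the sets $\kappa_{t_i}(U)$ is normalised by $U$ and contains every $t_i$. It is therefore normal in $G$, and so equals $H$. By Lemma 3.1, $H$ is compactly generated. In particular, $H/K$ is countable.

If $K$ were finite, $H$ would be discrete and finitely generated, so its centraliser in $G$ would be open by Lemma 3.1. But that centraliser is $Z(G)=1$, because $H$ is dense. So $K$ is infinite and $H$ is non-discrete.

Let $N$ be a closed normal subgroup of $H$. For $h\in N$, the set $\kappa_h^{-1}(N)$ is closed in $G$ and contains $H$, so it is all of $G$. Thus $N\trianglelefteq G$, and $N$ is $1$ or $H$. This proves that $H\in\mathscr S$.

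By the beginning of this section, $H$ itself has a smallest non-trivial normal subgroup. That subgroup is characteristic in $H$, hence normal in $G$, hence equal to $H$. So $H$ is abstractly simple. ∎

Let $\phi:U\to\bar U=U/K$ be the quotient map, and put $\bar D=\phi(H\cap U)$. Then $\bar D$ is a countable dense normal subgroup of $\bar U$. Since $G=HU$,
$$G/H\cong \bar U/\bar D. \tag{2}$$

The next proof uses a commutator argument of Thompson–Wielandt type.

**Lemma 3.2.** *$\bar U$ has an open normal subgroup $P$ that is second countable and prosoluble, and whose order involves only finitely many primes.*

*Proof.* By Lemma 3.1, $[t_i,w]\in K$ for all $w$ close enough to $1$ in $G$. So there is an open normal subgroup $W$ of $U$ such that
$$gWg^{-1}\le U\quad(g\in C^2),\qquad \phi(t_iwt_i^{-1})=\phi(w)\quad(w\in W,\ 1\le i\le m).$$
Put $W_0=W$ and $W_n=\bigcap_{g\in C^n}gWg^{-1}$. These form a descending sequence of open normal subgroups of $U$. Their intersection is a compact normal subgroup of $G$, so it is trivial.

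Since $W_{n+1}=\bigcap_{g\in C^n}gW_1g^{-1}$, the group $W_n/W_{n+1}$ embeds in a direct power of the finite group $W/W_1$. So $W$, and hence $P=\phi(W)$, is second countable and involves only finitely many primes.

Fix $n$ and put $A_i=t_iW_nt_i^{-1}\le U$. Then
$$W_{n+1}=A_1\cap\dots\cap A_m,\qquad \phi(A_i)=\phi(W_n).$$
The groups $A_i$ normalise one another, because $t_j^{-1}A_it_j\le U$ normalises $W_n$. So the iterated commutator $[A_1,A_2,\dots,A_m]$ lies in $W_{n+1}$. Applying $\phi$, we see that the $m$-th term of the lower central series of $\phi(W_n)$ lies in $\phi(W_{n+1})$.

Thus each $\phi(W_n)/\phi(W_{n+1})$ is nilpotent. The groups $\phi(W_n)$ form a neighbourhood basis of the identity, so $P$ is prosoluble. ∎

Since $\bar U=P\bar D$, equation (2) gives $G/H\cong P/(P\cap\bar D)$. **This proves the "only if" half of Theorem B.**

**Proof of Theorem A(2) and A(3).** Let $\bar U^{\rm ab}=\bar U/\overline{[\bar U,\bar U]}$. We first show that if $\bar U^{\rm ab}$ is finite, then $H=G$.

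Choose a finite set $F\subseteq\bar D$ that maps onto both $\bar U^{\rm ab}$ and $\bar U/P$. By (F2), we may take $F$ to be a union of conjugacy classes of $\bar U$. The group $\bar U/\overline{\langle F\rangle}$ is a quotient of $P$ with no non-trivial continuous abelian quotient, so it is trivial. Hence the centre of $\bar U$ is the centraliser of $F$, which is open. By Schur's theorem, $[\bar U,\bar U]$ is finite, so $\bar U$ is finite. Then $H$ is open and dense in $G$, so $H=G$.

This proves A(3) when $U/\overline{[U,U]}$ is finite. If $U$ is just infinite, then $K\neq1$ is open, and again $H=G$.

If $H\ne G$, then $\bar U^{\rm ab}$ is an infinite profinite group, so it is uncountable. Its quotient by the countable image of $\bar D$ is a non-trivial abelian quotient of $G$, by (2). So $G$ is not perfect. Conversely, if $G$ is abstractly simple then it is perfect, since it is not abelian. ∎

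## 4. Prosoluble quotients of groups acting on trees

We now begin the construction of examples.

**Proposition 4.1.** *Let $P$ be an infinite second countable prosoluble group involving only finitely many primes. There are a locally finite regular tree $T$ of degree at least $3$ with vertex set $\Omega$, a vertex $o$, a closed subgroup $L\le\operatorname{Aut}(T)$, and a continuous homomorphism $\pi:L\to P$, such that:*

* **(L1)** *$\pi(L_o)=P$, and $\ker\pi$ is transitive on $\Omega$;*
* **(L2)** *for every open subgroup $P'\le P$, there are vertices $\omega$ arbitrarily far from $o$ with $\pi(L_o\cap L_\omega)\le P'$.*

For $P=1+p\mathbb Z_p$, one can take the affine group $L=\mathbb Q_p\rtimes(p^{\mathbb Z}\times P)$ acting on the tree of balls of $\mathbb Q_p$, with $o=\mathbb Z_p$ and $\omega=p^{-n}+\mathbb Z_p$. A reader who wants only one counterexample to abstract simplicity can go directly to §5.

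*Proof.* Choose a neighbourhood basis of open subgroups $P=P_0>P_1>\cdots$, where $P_j$ is normal in $P_{j-1}$ of prime index $q_j$. The set $\varpi=\{q_j:j\ge1\}$ is finite.

Put $X_j=P/P_j$, and let $h\mapsto\bar h$ denote the projection $X_j\to X_{j-1}$. Right multiplication by a chosen generator of $P_{j-1}/P_j$ is a permutation $h\mapsto h^+$ of $X_j$. It commutes with the left action of $P$, and its orbits are the fibres of the projection.

**The tree.** Let $T$ have oriented edges labelled $a$, $b$ and $c_q$ ($q\in\varpi$). Each vertex has one outgoing edge of each label, one incoming $a$-edge, one incoming $b$-edge, and $q$ incoming $c_q$-edges. Following outgoing edges defines permutations $a,b$ of $\Omega$ and $q$-to-one maps $c_q:\Omega\to\Omega$.

For each $q$, fix a permutation $z_q$ of $\Omega$ whose orbits are the fibres of $c_q$. Let $\Gamma$ be the closed group of automorphisms of $T$ that preserve labels and orientations and commute with every $z_q$.

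**Systems.** A *system* is a family of permutations $\theta_h$ of $\Omega$, indexed by $h\in\bigsqcup_jX_j$, satisfying the following conditions. For $h\in X_0$ we require $\theta_h=b$. For $j\ge1$, $h\in X_j$ and $q=q_j$ we require
$$c_q\theta_h=\Theta_hc_q,\qquad \theta_{h^+}=z_q\theta_h=\theta_hz_q,\qquad\text{where }\ \Theta_h=a^j\,\theta_{\bar h}\,a\,\theta_{\bar h}\,a^j. \tag{3}$$

Systems exist, by induction on $j$. For one $h$ in each fibre of $X_j\to X_{j-1}$, define $\theta_h$ by choosing a $z_q$-equivariant bijection $c_q^{-1}(v)\to c_q^{-1}(\Theta_hv)$ for every $v$. The second equation in (3) then defines $\theta$ on the rest of that fibre.

Let $\varepsilon=\pm1$, $j\geq 1$, $h\in X_j$ and $q=q_j$. By induction, the geodesic from $x$ to $\theta_h^\varepsilon x$ is the following concatenation, which has no backtracking:

> one $c_q$-edge; $j$ $a$-edges; a geodesic for $\theta_{\bar h}^\varepsilon$; one $a$-edge; a geodesic for $\theta_{\bar h}^\varepsilon$; $j$ $a$-edges; one $c_q$-edge traversed backwards.

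The listed $a$-edges are traversed in direction $\varepsilon$. The length $\ell_j$ of this geodesic satisfies $\ell_0=1$ and $\ell_j=2\ell_{j-1}+2j+3$. In particular it is odd.

The geodesic from a vertex $v$ to $\Theta_h^\varepsilon v$ has length $2(j+\ell_{j-1})+1$. Call its first $j+\ell_{j-1}$ edges the *head of type $(j,\varepsilon,\bar h)$ at $v$*. The head ends at $\theta_{\bar h}^\varepsilon a^{\varepsilon j}v$. We claim:

* **(a)** For each $x$, $j$ and $\varepsilon$, the map $h\mapsto\theta_h^\varepsilon x$ is injective on $X_j$.
* **(b)** A geodesic starting at $v$ begins with a head of at most one type.

For (a), use induction on $j$. If $\theta_h^\varepsilon x=\theta_{h'}^\varepsilon x$, then the two heads at $c_qx$ have the same endpoint, so $\bar h=\overline{h'}$. Then $h=h'$ by (3), since all orbits of $z_q$ have size $q$. For (b), the initial run of $a$-edges determines $j$ and $\varepsilon$, and then (a) determines $\bar h$.

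**Claim.** *Let $\theta,\theta'$ be systems and let $o,o'\in\Omega$. There is $g\in\Gamma$ with $go=o'$ and $g\theta_h=\theta'_hg$ for all $h$.*

Let $B_n$ and $S_n$ be the ball and sphere of radius $n$ about $o$. Inductively, we construct an isomorphism $g$ of labelled oriented trees from $B_n$ onto the ball of radius $n$ about $o'$, such that:

* $g$ is $z_q$-equivariant on $c_q^{-1}(v)$ for all $v\in B_{n-1}$ and all $q$;
* $g\theta_hx=\theta_h'gx$ whenever $x,\theta_hx\in B_n$.

Start with $go=o'$. Given $g$ on $B_n$, we extend it to the neighbours of each $v\in S_n$. Its values at $a^{\pm1}v$, $b^{\pm1}v$ and $c_qv$ are forced. It remains to choose $z_q$-equivariant bijections $c_q^{-1}(v)\to c_q^{-1}(gv)$.

Suppose first that $v'=\Theta_h^\varepsilon v$ lies in $B_{n-1}$ for some $j\ge1$, $h\in X_j$ and $\varepsilon$. Then more than half of the geodesic from $v$ to $v'$ runs towards $o$. So the geodesic from $v$ to $o$ begins with the head of type $(j,\varepsilon,\bar h)$, and by (b) this type is determined by $v$. Put $q=q_j$. The edge from $v$ towards $o$ is an $a$-edge, so $c_q^{-1}(v)\subseteq S_{n+1}$. On this fibre define
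$$g=(\theta_h')^{-\varepsilon}\,g\,\theta_h^{\varepsilon}. \tag{4}$$
The right side is already defined and is $z_q$-equivariant, because $\theta_h^\varepsilon$ maps $c_q^{-1}(v)$ onto $c_q^{-1}(v')$ and $v'\in B_{n-1}$. By (3), it does not depend on the choice of $h$ above $\bar h$. The geodesic from $v$ to $v'$ lies in $B_n$, so the inductive hypothesis gives $gv'=(\Theta'_h)^\varepsilon gv$. Hence (4) maps $c_q^{-1}(v)$ onto $c_q^{-1}(gv)$.

On every fibre over $S_n$ not treated by (4), choose any equivariant bijection extending the value already assigned, if there is one. At most one point of such a fibre lies in $B_n$, so this is possible.

We check the second inductive condition. It is automatic for $h\in X_0$. For $h\in X_j$ with $j\geq1$, the distance $\ell_j$ is odd, so every new instance concerns a pair $x\in S_{n+1}$, $\theta_h^\varepsilon x\in B_n$. Apart from $x$, the geodesic joining this pair lies in $B_n$. So $v=c_{q_j}x$ lies in $S_n$ and $\Theta_h^\varepsilon v$ lies in $B_n$. These two vertices are at odd distance, so $\Theta_h^\varepsilon v\in B_{n-1}$. The required equation is then (4). This proves the Claim.

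**The group.** Fix a system $\theta$ and a vertex $o$. Let
$$L=\{(g,p)\in\Gamma\times P:\ g\theta_hg^{-1}=\theta_{ph}\text{ for all }h\},\qquad \pi(g,p)=p .$$
This is a closed subgroup of $\Gamma\times P$. By (a), $g$ determines $p$. Since $P$ is compact, the first projection identifies $L$, as a topological group, with a closed subgroup of $\operatorname{Aut}(T)$.

For each $p\in P$, the family $\theta'_h=\theta_{ph}$ is a system. So the Claim gives (L1).

Let $h\in X_j$ be the trivial coset and put $\omega_j=\theta_ho$, a vertex at distance $\ell_j$ from $o$. If $(g,p)\in L$ fixes $o$ and $\omega_j$, then $\theta_{ph}o=\theta_ho$, so $p\in P_j$ by (a). This gives (L2). ∎

## 5. The examples

We prove the "if" half of Theorem B. Let $(P,D)$ be admissible. If $P$ is finite, then $P/D=1$ and any abstractly simple group in $\mathscr S$ will do. So assume that $P$ is infinite, and take $\Omega,o,L,\pi$ from Proposition 4.1.

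Our group will consist of almost automorphisms of a forest, in the spirit of the groups of Neretin, Röver and Nekrashevych (see [GR]). The forest has infinite valency, as in Smith's construction [S]. The homomorphism to $P/D$ will record the common class of all the local actions of an element.

### 5.1. The forest

Choose $m_1,\dots,m_k\in\ker\pi$ sending $o$ to its neighbours in $T$. They generate a group that is transitive on $\Omega$.

Let $Q$ be a finitely generated perfect group with an element $\tau$ of infinite order, for instance $\mathrm{SL}_3(\mathbb Z)$. Write $e$ for its identity. The group $\Lambda=L\times Q$ acts on the alphabet $\mathcal A=\Omega\sqcup Q$: the factor $L$ acts on $\Omega$, the factor $Q$ acts on itself by left multiplication, and each fixes the other part pointwise. Every non-trivial element of $\Lambda$ moves infinitely many letters. Extend $\pi$ to $\Lambda$ by $\pi(Q)=1$.

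Let $\mathcal A^*$ be the rooted tree of finite words. We let $\Lambda$ act on it by changing only the first letter. Let
$$\mathcal W=r_1\mathcal A^*\sqcup r_2\mathcal A^*\sqcup r_3\mathcal A^*$$
be the vertex set of three copies of this tree. The *cone* at $w\in\mathcal W$ is $w\mathcal A^*$. For a permutation $\alpha$ of $\mathcal A^*$, let $\alpha^{(w)}$ be the permutation of $\mathcal W$ that sends $wv$ to $w\alpha(v)$ and fixes everything outside that cone.

For an automorphism $\alpha$ of the rooted tree $\mathcal A^*$, let $\tilde\alpha$ act as a copy of $\alpha$ below each of the letters $\tau^i\in Q$, $i\ge0$, and trivially elsewhere. We have Tits' commutator identity (compare [T2] and [C, Lemma 7.1]):
$$[\tilde\alpha^{(w)},\tau^{(w)}]=\alpha^{(we)}. \tag{5}$$

Consider the permutations $g$ of $\mathcal W$ for which there are *local actions* $\lambda(g,w)\in\Lambda$ such that
$$g(wx)=g(w)\,\lambda(g,w)(x)\qquad\text{for all but finitely many }(w,x)\in\mathcal W\times\mathcal A. \tag{6}$$
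The local actions are unique, because non-trivial elements of $\Lambda$ move infinitely many letters. These permutations form a group, and
$$\lambda(gh,w)=\lambda(g,hw)\lambda(h,w).$$
Put $\pi(g,w)=\pi(\lambda(g,w))$. Let $\mathcal F$ be the subgroup of those $g$ for which the coset $\pi(g,w)D$ is independent of $w$. This coset defines a homomorphism
$$\rho:\mathcal F\to P/D .$$

**Lemma 5.1.** *Every non-trivial $g\in\mathcal F$ maps some cone to a set disjoint from it.*

*Proof.* Let $g(w)=w'\ne w$. For all but finitely many letters $x$, equation (6) holds at $(w,x)$ and throughout the cone at $wx$. Then $g$ maps that cone into the cone at $w'x'$, where $x'=\lambda(g,w)(x)$. These cones are disjoint unless $wx$ is a prefix of $w'$ or $w'x'$ is a prefix of $w$. That excludes at most two further letters. ∎

### 5.2. The generators

**The compact group $U$.** Let $U$ consist of the automorphisms $u$ of the forest that fix the three roots, have all local actions in $L_o$, and have $\pi(u,w)$ independent of $w$. Write $\pi(u)$ for this common value.

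Local actions identify $U$ with a closed subset of $L_o^{\mathcal W}$. So $U$ is a profinite subgroup of $\operatorname{Sym}(\mathcal W)$, for the topology of pointwise convergence. By (L1), $\pi:U\to P$ is a continuous surjection.

**The finitely generated group $E$.** Fix distinct letters $x_1,\dots,x_5$ with $x_1=o$ and $x_2=e$. Define two copies of $\operatorname{Alt}(7)$, acting by replacement of prefixes:

* $B$ permutes the cones at $r_2,\ r_3,\ r_1x_1,\dots,r_1x_5$;
* $B'$ permutes the cones at $r_1,\ r_3,\ r_2x_1,\dots,r_2x_5$.

Both fix all other vertices, and both lie in $\mathcal F$ with trivial local actions. Put $\mu_i=m_i^{(r_1)}$ and
$$E=\big\langle\, Q^{(r_1)},\ B,\ B',\ \mu_iB'\mu_i^{-1}\ (1\le i\le k)\,\big\rangle\le\mathcal F .$$

The group $E$ commensurates $U$. Indeed, $B$ and $B'$ conjugate into $U$ the open subgroup of $U$ fixing all the vertices $r_1x_i$ and $r_2x_i$. Also, if $l\in\Lambda$ and $\pi(l)=1$, then $l^{(r_1)}$ conjugates into $U$ the open subgroup of those $u$ with $l\,\lambda(u,r_1)\,l^{-1}\in L_o$.

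**Lemma 5.2.** *For all $w,w'\in\mathcal W$ there is $g\in E$ with $g(wv)=w'v$ for every $v\in\mathcal A^*$. Hence $g\alpha^{(w)}g^{-1}=\alpha^{(w')}$ for every $\alpha$.*

*Proof.* Write $w\sim w'$ if such a $g$ exists. This is an equivalence relation, and $w\sim w'$ implies $wx\sim w'x$. Using $B$ and $B'$, we get $r_1\sim r_3\sim r_2\sim r_1o\sim r_1e$.

If $\beta\in B'$ sends $r_1$ to $r_3$, then $E$ contains $[\mu_i,\beta]=m_i^{(r_1)}\,(m_i^{(r_3)})^{-1}$. So $r_1x\sim r_1m_i(x)$ for every letter $x$. Using also $Q^{(r_1)}$, we get $r_1x\sim r_1$ for all $x\in\mathcal A$. Induction on the length of $w$ gives $w\sim r_1$ for all $w$. ∎

**The element $y$.** We encode all of $D$ in one element. The idea comes from the wreath product embedding theorems of B. H. Neumann, H. Neumann and P. Hall. Here the encoding must be equivariant, which is the purpose of (L2).

Enumerate $D=\{d_1,d_2,\dots\}$. By (F2) and (L2), there are $\omega_1,\omega_2,\ldots\in\Omega$, in distinct $L_o$-orbits, such that $\pi(L_o\cap L_{\omega_n})$ centralises $d_n$. Define $f:\Omega\to D$ by
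$$f(l\omega_n)=\pi(l)d_n\pi(l)^{-1}\quad(l\in L_o),$$
and $f=1$ outside these orbits. Then $f$ is well defined and surjective, and
$$f(l\omega)=\pi(l)f(\omega)\pi(l)^{-1}\qquad(l\in L_o,\ \omega\in\Omega). \tag{7}$$

For $d\in D$, choose an automorphism $\Delta_d$ of $\mathcal A^*$ all of whose local actions lie in $L_o\cap\pi^{-1}(d)$. Let $y$ act as $\tilde\Delta_{f(\omega)}$ on the cone at $r_1\omega$, for every $\omega\in\Omega$, and trivially elsewhere. This is an automorphism of the forest with local actions in $L_o$, and
$$\pi(y,w)=\begin{cases}f(\omega)&\text{if }w\in r_1\omega x\mathcal A^*\text{ with }\omega\in\Omega,\ x\in\{\tau^i:i\ge0\},\\ 1&\text{otherwise.}\end{cases}$$
So $y\in\mathcal F$.

The element $y$ normalises $U$. To see this, let $u\in U$ and $p=\pi(u)$. Since $L_o$ fixes the letters in $Q$, equation (7) gives $\pi(y,uw)=p\,\pi(y,w)\,p^{-1}$ for all $w$. Therefore
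$$\pi(yuy^{-1},yw)=\pi(y,uw)\,p\,\pi(y,w)^{-1}=p ,$$
and so $yuy^{-1}\in U$. The same argument applies to $y^{-1}$, because $\pi(y^{-1},w)=\pi(y,w)^{-1}$.

### 5.3. The group

Define
$$G=\langle\, U,\ E,\ yEy^{-1}\rangle\le\mathcal F .$$
It commensurates $U$, so by (F1) it has a group topology in which $U$ is compact and open. Since $U$ is an infinite profinite group and $E$ is finitely generated, $G$ is a non-discrete compactly generated t.d.l.c. group.

**Proposition 5.3.** *$G$ is topologically simple, and $\rho$ induces an isomorphism $G/H(G)\cong P/D$.*

*Proof.* Let $R_w$ be the group of elements of $G$ supported in the cone at $w$. By Lemma 5.2, these groups are all conjugate. Let $H$ be the common normal closure in $G$ of the groups $[R_w,R_w]$.

**Step 1. Every non-trivial normal subgroup $N$ contains $H$.**

This is the usual double commutator argument. Take $1\ne g\in N$. By Lemma 5.1, $g$ displaces the cone at some $w$. For $s,t\in R_w$, the element $gs^{-1}g^{-1}$ commutes with $s$ and $t$. Hence $[s,t]=[[s,g],t]\in N$.

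**Step 2. $H$ contains $E$ and $yEy^{-1}$. Hence $G=HU$.**

Every perfect subgroup of $G$ supported in a cone lies in $H$. This covers $Q^{(r_1)}$ and $yQ^{(r_1)}y^{-1}$.

Each of $B$ and $B'$ contains a copy of $\operatorname{Alt}(5)$ supported in the cone at a root. The elements $\mu_i$ and $y$ preserve the three root cones, so the same is true of every copy of $\operatorname{Alt}(7)$ among the generators of $E$ and $yEy^{-1}$. Each such copy is simple and meets $H$ non-trivially, so it lies in $H$.

**Step 3. $H$ contains every $u\in U$ with $\pi(u)\in D$.**

By Lemma 5.2, $\tau^{(w)}\in E\le H$ for all $w$.

Let $\alpha$ be an automorphism of $\mathcal A^*$ with all local actions in $L_o\cap\ker\pi$. Then $\tilde\alpha^{(r_1)}\in U$, so $\alpha^{(r_1e)}\in H$ by (5). By Lemma 5.2, $\alpha^{(r_i)}\in H$ for $i=1,2,3$. Thus $H$ contains the kernel of $\pi:U\to P$.

Now let $d\in D$, choose $\omega$ with $f(\omega)=d$, and put $w=r_1\omega$. By (5) and Step 2,
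$$\Delta_d^{(we)}=[y,\tau^{(w)}]=\big(y\tau^{(w)}y^{-1}\big)\big(\tau^{(w)}\big)^{-1}\in H .$$
By Lemma 5.2, $H$ contains $\Delta_d^{(r_1)}\Delta_d^{(r_2)}\Delta_d^{(r_3)}$. This is an element of $U$ with image $d$ under $\pi$, which completes Step 3.

**Conclusion.** The map $\pi:U\to P$ is open and $D$ is dense, so $H\cap U$ is dense in $U$. Since $G=HU$, the subgroup $H$ is dense in $G$. By Step 1, $G$ is topologically simple and $H=H(G)$.

The homomorphism $\rho|_G$ is onto, and its kernel meets $U$ in $\pi^{-1}(D)$. This kernel is non-trivial, so it contains $H$. Since $G=HU$, it equals $H\,\pi^{-1}(D)$, which is $H$ by Step 3. ∎

This completes the proof of Theorem B.

## 6. Proof of Corollary C

**(1)** Let $F$ be a finite soluble group. The pair $\big(\prod_{\mathbb N}F,\ \bigoplus_{\mathbb N}F\big)$ is admissible. Taking limits along a non-principal ultrafilter maps its quotient onto $F$. So $F$ is a quotient of a group in $\mathscr S$, by Theorem B.

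Conversely, by Theorem B, a finite quotient $F$ of a group in $\mathscr S$ is an abstract quotient of a prosoluble group $P$. For each prime $p$, write $P=P_pP_{p'}$ as the product of a Sylow pro-$p$ subgroup and a Hall pro-$p'$ subgroup.

If a prime $\ell$ does not divide the order of a profinite group, then the $\ell$-th power map is surjective on that group and on all its abstract quotients. Hence the images of $P_p$ and $P_{p'}$ in $F$ are a $p$-group and a $p'$-group. So $F$ has a $p$-complement for every $p$, and it is soluble by P. Hall's theorem.

**(2)** Property (S1) follows from Theorem A(1). By the criterion of [CRW2] quoted in §1, (S2) is therefore equivalent to abstract simplicity. By Theorem B, it can fail.

**(3)** Take $G\in\mathscr S$ with $H=H(G)\ne G$, and give $H$ the topology of §3, so that $H\in\mathscr S$. By Lemma 3.1, conjugation defines a continuous homomorphism $G\to\operatorname{Aut}(H)$. It is injective, since the centraliser of $H$ in $G$ is $Z(G)=1$. As $H$ is dense in $G$, each $g\in G\setminus H$ induces a non-inner automorphism of $H$ that is a limit of inner ones. ∎
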